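\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\title[Positive Dimension and Free Subgroups]
{Groups of Positive Dimension on Rooted Trees and Their Free Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hdim}{hdim}

\providecommand{\calT}{\mathcal{T}}
\providecommand{\calG}{\mathcal{G}}
\providecommand{\bbN}{\mathbb{N}}
\providecommand{\bbZ}{\mathbb{Z}}
\providecommand{\bbF}{\mathbb{F}}

\begin{document}

\begin{abstract}
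We prove that a closed group of automorphisms of a spherically symmetric rooted tree of bounded
valency contains a non-abelian free subgroup whenever its Hausdorff dimension is positive. In
particular, such a group satisfies no law. This solves, for abstract free subgroups, a problem of
Ab\'ert and Vir\'ag.

For pro-$p$ groups we show that random elements generate a free group almost surely and that no
pro-$p$ identity holds. Positive dimension can be weakened to the divergence of a series, and this
threshold is optimal. The proof uses the
boundary representation in characteristic~$p$.
\end{abstract}

\maketitle

\section{Introduction}

This article asks how large a group of automorphisms of a rooted tree can be if it has no free
subgroups. Let $\calT$ be a spherically symmetric rooted tree with levels $L_0,L_1,\dots$, so that
all vertices in $L_{n-1}$ have the same finite number $m_n\geq 2$ of descendants. For a closed
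subgroup $G$ of the profinite group $\calG=\Aut(\calT)$ we write $G(n)$ for the kernel of its action
on $L_n$. The usual measure for the size of $G$ is its \emph{Hausdorff dimension}
\[
  \hdim(G)=\liminf_{n\to\infty}\frac{\log|G:G(n)|}{\log|\calG:\calG(n)|};
\]
see \cite{BaSh}. The most studied case is that of the closed subgroups of $\Gamma(p)$, the
infinitely iterated wreath product of cyclic groups of prime order $p$, acting on the $p$-regular
tree. There one usually replaces $\calG$ by $\Gamma(p)$ in the denominator, which multiplies the
dimension by a constant.

The general theory of this invariant goes back to Ab\'ert and Vir\'ag \cite{AV}. They showed that
soluble subgroups of $\Gamma(p)$ have dimension zero and that closed subgroups of full dimension
contain non-abelian free subgroups. They also raised the problem whether \emph{positive} dimension
is enough to guarantee free subgroups. The strongest form of the problem asks for a free pro-$p$
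subgroup. As far as we know, it has remained open even whether a group of positive dimension can
satisfy a law.

Free subgroups are known to exist when the group acts independently on disjoint subtrees. This
covers iterated wreath products \cite{Bh} and profinite branch groups \cite{Wi}, and Ab\'ert
\cite{Ab} proved that random elements of a profinite weakly branch group generate a free group. The
closest result to ours is due to Fari\~na-Asategui \cite{FA}, who showed that \emph{self-similar}
groups of positive dimension satisfy no law. The same article shows that groups of positive
dimension need not be weakly branch. Our first theorem needs neither self-similarity nor
transitivity nor finite generation.

\begin{theorem}\label{thm:free}
Assume that the sequence $(m_n)$ is bounded, and let $G\leq\calG$ be a closed subgroup of positive
Hausdorff dimension. Then $G$ contains a non-abelian free subgroup.

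If $G$ is a pro-$p$ group, then for every $k$ almost every $k$-tuple in $G$ is a basis of an
abstract free group, and $G$ contains a dense free subgroup.
\end{theorem}

The quantity which really matters is smaller in scale than the dimension. We put
\[
  \Lambda(G)=\sum_{n=1}^{\infty}\frac{\log|G(n-1):G(n)|}{|L_n|}.
\]
This series diverges if $\hdim(G)>0$, and Theorem~\ref{thm:free} holds for every $G$ with
$\Lambda(G)=\infty$. It is a consequence of the next result, in which $\calT$ may have unbounded
valency. Let $F_k$ be the free pro-$p$ group of rank $k$. The \emph{depth} of a non-trivial element
$r\in F_k$ is the least degree of a non-constant term in its Magnus expansion modulo $p$; see
Section~\ref{sec:magnus}.

\begin{theorem}\label{thm:identity}
Let $G\leq\calG$ be a closed pro-$p$ subgroup and let $r\in F_k$ be a non-trivial element of depth
$m$.
\begin{enumerate}
\item\label{it:identity} If $r(s)=1$ for all $s\in G^k$, then
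$\displaystyle\Lambda(G)\leq (m-1)\frac{\log p}{p-1}$.
\item\label{it:probable} If $r(s)=1$ for all $s$ in a subset of $G^k$ of positive Haar measure, then
$\Lambda(G)<\infty$.
\end{enumerate}
\end{theorem}

The convergence in \eqref{it:probable} cannot be improved to any faster decay of the summands, even
for elementary abelian groups; see Example~\ref{ex:sharp}.

A condition in the proof resembles one in Kionke's work \cite{Ki} on the representation of $G$ on the
locally constant functions on the boundary of $\calT$. He calls a spherically transitive action
\emph{locally $2$-transitive} if the common stabiliser of any two distinct vertices $u,v$ of the
same level is transitive on $D(u)\times D(v)$, where $D(u)$ is the set of descendants of $u$. He
shows that this condition on just two vertices at a time determines the irreducible constituents of
the boundary representation, provided that the characteristic of the field does not divide the
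order of $G$.

We use a similar two-vertex condition for a pro-$p$ group over the field $\bbF_p$. Here all
composition factors are trivial, and the condition tells us how they are glued together. We apply it
to certain graded pieces of the groups $G(n-1)/G(n)$, and we call two levels \emph{linked} if it
holds for one of these pieces. A chain of $m$ linked levels rules out every identity of depth $m$.
Conversely, if there is no such chain, then a short count bounds $\Lambda(G)$.

For spherically transitive groups long chains exist under a much weaker hypothesis, which is also
satisfied by groups of very slow growth.

\begin{theorem}\label{thm:transitive}
Let $G\leq\Gamma(p)$ be closed and spherically transitive, and assume that $|G(n-1):G(n)|$ tends to
infinity. Then every non-trivial $r\in F_k$ vanishes only on a null subset of $G^k$. In particular,
almost every $k$-tuple in $G$ is a basis of an abstract free group.
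\end{theorem}

We do not prove that a group of positive dimension contains a free \emph{pro-$p$} subgroup. The
final Remark~\ref{rem:prop} explains what our method gives in this direction.

\subsection{Applications to laws}

A law of an abstract subgroup of $\calG$ is also a law of its closure. Theorem~\ref{thm:identity}
therefore restricts the action of every group which satisfies a law, and the restriction depends
only on the length of the law.

\begin{corollary}\label{cor:law}
Assume that $m_n\leq d$ for all $n$. If a subgroup of $\calG$ satisfies a non-trivial law of length
$\ell$, then its closure $G$ has Hausdorff dimension zero and
\[
  \Lambda(G)\leq(\ell-1)\sum_{p\leq d}\frac{\log p}{p-1},
\]
where the sum runs over primes.
\end{corollary}

This extends the theorem of Ab\'ert and Vir\'ag on the dimension of soluble groups to all proper
varieties of groups. Theorem~\ref{thm:free} also applies to conditions which are not given by a
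single law. For instance, on a tree of bounded valency all closed torsion subgroups and all closed
Engel subgroups have dimension zero.

\section{Preliminaries on profinite groups}

We collect three elementary facts. Subgroups of profinite groups are closed unless they are called
abstract or free, and $\mu$ denotes the normalised Haar measure.

\subsection{The Magnus expansion}\label{sec:magnus}

Let $z_1,\dots,z_k$ be a basis of $F_k$. The assignment $z_i\mapsto 1+Z_i$ embeds $F_k$ into the
group of units of the ring $\bbF_p\langle\!\langle Z_1,\dots,Z_k\rangle\!\rangle$ of power series in
non-commuting variables; see \cite[Ch.~7]{Ko}. The depth of $r\neq1$ is the least degree of a
monomial which occurs in $r-1$.

Suppose that a pro-$p$ group $G$ acts continuously on a finite-dimensional $\bbF_p$-vector space.
Then the operators $g-1$ generate a nilpotent algebra. For $s=(s_1,\dots,s_k)\in G^k$, the operator
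$r(s)$ is obtained by substituting $Z_i=s_i-1$ in the series $r$.

\begin{lemma}\label{lem:depth}
A non-trivial reduced word of length $\ell$ in $z_1,\dots,z_k$ is a non-trivial element of $F_k$ of
depth at most $\ell$.
\end{lemma}
\begin{proof}
Write the word as $z_{i_1}^{a_1}\cdots z_{i_s}^{a_s}$ with $a_t\neq0$ and $i_t\neq i_{t+1}$. Let
$a_t=q_tb_t$, where $q_t$ is a power of $p$ and $p\nmid b_t$. The $t$-th factor is a series in
$Z_{i_t}$ alone, and it begins with $1+b_tZ_{i_t}^{q_t}$. Hence the coefficient of
$Z_{i_1}^{q_1}\cdots Z_{i_s}^{q_s}$ in the product is $b_1\cdots b_s\neq0$. This monomial has degree
at most $\ell$.
\end{proof}

\subsection{Sets of positive measure}

The following is the familiar density theorem for profinite groups.

\begin{lemma}\label{lem:density}
Let $G\leq\calG$, let $S\subseteq G^k$ be a closed subset of positive measure, and let
$\varepsilon>0$. There are $n\in\bbN$ and a coset $C$ of $G(n)^k$ such that
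$\mu(S\cap C)>(1-\varepsilon)\mu(C)$.
\end{lemma}
\begin{proof}
The sets $S_n=S\cdot G(n)^k$ decrease to $S$. So $\mu(S)>(1-\varepsilon)\mu(S_n)$ for large $n$, and
one of the cosets of $G(n)^k$ which make up $S_n$ has the required property.
\end{proof}

\subsection{The series $\Lambda$}

\begin{lemma}\label{lem:series}
Let $G\leq\calG$.
\begin{enumerate}
\item\label{it:zero} If $\Lambda(G)<\infty$, then $\log|G:G(n)|/\log|\calG:\calG(n)|$ tends to zero.
\item\label{it:sylow} Assume that $m_n\leq d$ for all $n$, and let $P_p$ be a Sylow pro-$p$ subgroup
of $G$. Then $\Lambda(G)=\sum_{p\leq d}\Lambda(P_p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda_n$ be the $n$-th summand of $\Lambda(G)$. Since $|L_j|\leq 2^{j-n}|L_n|$ for $j\leq n$,
we have
\[
  \frac{\log|G:G(n)|}{|L_n|}\leq\sum_{j=1}^n2^{j-n}\lambda_j .
\]
The right hand side tends to zero if $\lambda_n$ does. On the other hand,
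$\log|\calG:\calG(n)|\geq|L_{n-1}|\log(m_n!)\geq\frac12|L_n|\log2$. This proves \eqref{it:zero}.

The group $G(n-1)/G(n)$ embeds in a direct power of $\Sym(m_n)$, so its order involves only primes
$p\leq d$. As $G(n-1)$ is normal in $G$, the intersection $P_p(n-1)=P_p\cap G(n-1)$ is a Sylow
pro-$p$ subgroup of $G(n-1)$. Thus $|P_p(n-1):P_p(n)|$ is the $p$-part of $|G(n-1):G(n)|$, and
\eqref{it:sylow} follows.
\end{proof}

\section{Linked levels and identities}

\subsection{Notation}\label{sec:notation}

We first study a single orbit. Until the proof of Theorem~\ref{thm:identity} we fix a pro-$p$ group
$G$, an open normal subgroup $U$, and a finite or infinite chain of open subgroups
\[
  G=H_0>H_1>H_2>\cdots,\qquad |H_{i-1}:H_i|=p .
\]
The coset spaces $\Omega_i=G/H_i$ are the levels of a $p$-regular rooted tree on which $G$ acts
spherically transitively. Let $K_i$ be the kernel of the action on $\Omega_i$, and let $A_i$ be the
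algebra of all functions $\Omega_i\to\bbF_p$, with $(gf)(v)=f(g^{-1}v)$. We regard $A_{i-1}$ as a
subalgebra of $A_i$. The union $A=\bigcup_iA_i$ is the boundary representation of $G$ over $\bbF_p$.

We use the polynomial coordinates of Kaloujnine \cite{Ka}; compare \cite{GLNS}. As $H_i$ is normal
in $H_{i-1}$, it is the kernel of a homomorphism $\chi_i\colon H_{i-1}\to\bbF_p$. Choose
representatives $t$ for $G/H_{i-1}$ and define $x_i\in A_i$ by $x_i(thH_i)=\chi_i(h)$ for
$h\in H_{i-1}$. Then $(x_1,\dots,x_i)$ identifies $\Omega_i$ with $\bbF_p^i$, and the monomials
$x^\alpha=x_1^{\alpha_1}\cdots x_i^{\alpha_i}$ with $0\leq\alpha_l<p$ form a basis of $A_i$. By a
monomial we always mean one of these. Every $g\in G$ acts as an algebra automorphism with
\begin{equation}\label{eq:action}
  gx_i=x_i+a_i(g),\qquad a_i(g)\in A_{i-1}.
\end{equation}
We have $g\in K_i$ if and only if $a_1(g)=\dots=a_i(g)=0$. For $g,g'\in K_{i-1}$ and $h\in G$,
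equation \eqref{eq:action} gives $a_i(gg')=a_i(g)+a_i(g')$ and $a_i(hgh^{-1})=h\,a_i(g)$. Therefore
\[
  V_i=\{a_i(g)\mid g\in U\cap K_{i-1}\}\cong(U\cap K_{i-1})/(U\cap K_i)
\]
is a $G$-submodule of $A_{i-1}$. We call the level $i$ \emph{active} if $V_i\neq0$.

A non-zero submodule of $A_i$ contains a non-zero fixed vector, because $G$ is a pro-$p$ group. By
transitivity the fixed vectors are the constants. We shall use this repeatedly in the following form:
\begin{equation}\label{eq:constants}
  \text{every non-zero submodule of $A_i$ contains the function $1$.}
\end{equation}

Put $\omega_i=(2p)^i$ and give $x^\alpha$ the \emph{weight} $\sum_l\alpha_l\omega_l$. The weight
$\wt(f)$ of a function is the largest weight of a monomial occurring in it, and $\wt(0)=-\infty$.
Since $(p-1)\sum_{l<i}\omega_l<\omega_i/2$, we have
\begin{equation}\label{eq:half}
  \wt(f)<\omega_i/2\qquad\text{for all }f\in A_{i-1}.
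\end{equation}
Hence the weight orders the monomials lexicographically, with the variable of largest index being the
most significant. Every $f\neq0$ thus has a \emph{leading monomial}. The number of leading monomials
of the non-zero elements of a subspace equals its dimension.

The relation $x_l^p=x_l$ lowers weights, so $\wt(ff')\leq\wt(f)+\wt(f')$. By \eqref{eq:action} and
\eqref{eq:half} it follows that $\wt((g-1)f)<\wt(f)$ for all $g\in G$ and $f\neq0$.

\subsection{Linked levels: Definition and examples}

Two vertices are \emph{siblings} if they are distinct and have the same predecessor.

\begin{definition}
Let $j\geq1$. A submodule $W\subseteq A_j$ is \emph{locally $2$-transitive} if the map
$W\to\bbF_p^2$, $f\mapsto(f(u),f(v))$, is surjective for all siblings $u,v\in\Omega_j$.
\end{definition}

For $W=V_{j+1}$ this says that $U\cap K_j$ is transitive on $D(u)\times D(v)$. So it is the
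condition of \cite{Ki}, restricted to siblings. On an active level it can only fail for the obvious
reason.

\begin{lemma}\label{lem:dichotomy}
Let $j$ be active and let $W\subseteq A_j$ be a submodule. The following are equivalent.
\begin{enumerate}
\item\label{it:l2t} $W$ is locally $2$-transitive.
\item\label{it:notin} $W$ is not contained in $A_{j-1}$.
\item\label{it:linear} $W$ contains an element of $x_j+A_{j-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Functions in $A_{j-1}$ agree on siblings, so \eqref{it:l2t} implies \eqref{it:notin}. An element of
$x_j+A_{j-1}$ separates all siblings, and together with \eqref{eq:constants} this shows that
\eqref{it:linear} implies \eqref{it:l2t}.

Assume \eqref{it:notin}, and let $f\in W$ have degree $e$ in $x_j$, where $1\leq e<p$. Since $j$ is
active, \eqref{eq:constants} provides $z\in K_{j-1}$ with $zx_j=x_j+1$. It acts trivially on
$A_{j-1}$, so $(z-1)^{e-1}f\in W$ has degree exactly one in $x_j$. Hence the set of all
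$b\in A_{j-1}$ for which $W$ meets $bx_j+A_{j-1}$ is non-zero. By \eqref{eq:action} it is a
submodule, so it contains~$1$.
\end{proof}

We now cut $V_i$ into graded pieces. Let $j<i$, let $\nu$ be a monomial in the variables
$x_{j+1},\dots,x_{i-1}$ (possibly $\nu=1$), and let $A_{<\nu}$ be the span of all monomials of
weight less than $\wt(\nu)$. This space is $G$-invariant. Since the order is lexicographic, it is
also stable under multiplication by $A_j$. As $g\nu\in\nu+A_{<\nu}$, we get
$g(b\nu)\in(gb)\nu+A_{<\nu}$ for all $b\in A_j$. Therefore
\[
  V_i^{j,\nu}=\{b\in A_j\mid V_i\text{ meets }b\nu+A_{<\nu}\}
\]
is a submodule of $A_j$. For a monomial $\nu'\in A_j$, the product $\nu'\nu$ is a leading monomial
of $V_i$ if and only if $\nu'$ is a leading monomial of $V_i^{j,\nu}$.

\begin{definition}
Two active levels $j<i$ are \emph{linked}, written $j\to i$, if one of the modules $V_i^{j,\nu}$ is
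locally $2$-transitive. A \emph{chain of length $m$} is a sequence of active levels
$j_1\to j_2\to\dots\to j_m$.
\end{definition}

\begin{lemma}\label{lem:linked}
For active levels $j<i$ the following are equivalent.
\begin{enumerate}
\item The levels $j$ and $i$ are linked.
\item Some leading monomial of $V_i$ is divisible by $x_j$.
\item $V_i$ has a leading monomial $x_j\nu$, where $\nu$ involves only variables $x_l$ with $j<l<i$.
\end{enumerate}
\end{lemma}
\begin{proof}
An element of $A_j$ lies outside $A_{j-1}$ exactly if its leading monomial is divisible by $x_j$. So
the three statements say that some $V_i^{j,\nu}$ has the corresponding property in
Lemma~\ref{lem:dichotomy}.
\end{proof}

\begin{example}
Take $U=G$. For $G=\Gamma(p)$ with its natural action we have $V_i=A_{i-1}$, and any two levels are
linked. For $G=\bbZ_p$ and $H_i=p^i\bbZ_p$ the modules $V_i$ consist of the constants, and no two
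levels are linked. This action attains the bound in Theorem~\ref{thm:identity}\eqref{it:identity}
for the commutator, which has depth $2$.
\end{example}

\begin{example}
It is essential to test the graded pieces and not only the action itself. Let $p$ be odd. The first
congruence subgroup of $\GL_2(\bbZ_p)$ acts locally $2$-transitively on the $p$-regular tree
\cite{Ki}. Nevertheless it satisfies a non-trivial pro-$p$ identity, by a theorem of Zubkov
\cite{Zu}.
\end{example}

If there are no long chains, then the modules $V_i$ are small.

\begin{proposition}\label{prop:count}
If there is no chain of length $m$, then
\[
  \sum_{i\geq1}\frac{\dim V_i}{p^i}\leq\frac{m-1}{p-1}.
\]
\end{proposition}
\begin{proof}
Sort the active levels according to the length of a longest chain which ends there. This yields at
most $m-1$ classes, and no two levels in the same class are linked. Let $i_1<i_2<\cdots$ be the
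members of one class. By Lemma~\ref{lem:linked}, the leading monomials of $V_{i_t}$ involve none of
the variables $x_{i_1},\dots,x_{i_{t-1}}$. They are therefore monomials in $i_t-t$ variables, and
$\dim V_{i_t}\leq p^{i_t-t}$. The class contributes at most $\sum_{t\geq1}p^{-t}=1/(p-1)$.
\end{proof}

\subsection{Identities in the boundary representation}

We know nothing about the action of an element of $K_{i-1}$ below level $i$. The weights were chosen
so that this part of the action only contributes lower order terms. The leading term is a monomial
derivation, as in the Lie algebra of the iterated wreath product \cite{SN}.

\begin{lemma}\label{lem:leading}
Let $y\in K_{i-1}$, and suppose that $a_i(y)$ has leading monomial $\eta$ with coefficient $1$. Put
$\delta=\omega_i-\wt(\eta)>0$. For every monomial $x^\alpha$ we have
\[
  (y-1)x^\alpha=\eta\,\frac{\partial x^\alpha}{\partial x_i}+f
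  \qquad\text{with}\quad\wt(f)<\wt(x^\alpha)-\delta ,
\]
where the derivative is the formal one. In particular, $y-1$ lowers all weights by at least
$\delta$.
\end{lemma}
\begin{proof}
We expand $yx^\alpha=\prod_l(x_l+a_l(y))^{\alpha_l}$, where $a_l(y)=0$ for $l<i$. Replacing one
factor $x_i$ by $a_i(y)$ lowers the weight by at least $\delta$. Replacing a factor $x_l$ with $l>i$
by $a_l(y)$ lowers it by more than $\omega_l/2>\omega_i\geq\delta$, by \eqref{eq:half}. So apart
from $x^\alpha$ and $a_i(y)\,\partial x^\alpha/\partial x_i$, all terms have weight less than
$\wt(x^\alpha)-\delta$. The same is true of $(a_i(y)-\eta)\,\partial x^\alpha/\partial x_i$.
\end{proof}

The next proof combines two classical devices: the staircase of matrix units from the theory of
polynomial identities, and the linearisation of a coset identity, as in the work of Wilson and
Zelmanov \cite{WZ}. For related uses of linearisation in the study of identities which hold with
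positive probability see \cite{LS}.

\begin{proposition}\label{prop:cube}
Let $r\in F_k$ be non-trivial of depth $m$, and let $S=\{s\in G^k\mid r(s)=1\}$. If there is a chain
of length $m$, then
\[
  \mu(S\cap C)\leq(1-2^{-m})\,\mu(C)
\]
for every coset $C$ of $U^k$ in $G^k$.
\end{proposition}
\begin{proof}
Let $j_1\to\dots\to j_m$ be a chain. All operators below act on the finite-dimensional space
$A_{j_m}$.

\smallskip
\emph{Step 1: A staircase.}
To unify the notation, put $x_{j_0}=1$ and $\nu_1=1$. By \eqref{eq:constants} for $t=1$, and by
Lemma~\ref{lem:linked} for $t\geq2$, there are $y_t\in U\cap K_{j_t-1}$ such that $a_{j_t}(y_t)$ has
leading monomial $x_{j_{t-1}}\nu_t$ with coefficient $1$. Here $\nu_t$, for $t\geq 2$, involves only
variables $x_l$ with $j_{t-1}<l<j_t$. Thus the $\nu_t$ have no variables in common, and none of them
involves any of $x_{j_1},\dots,x_{j_m}$. So
\[
  v_t=x_{j_t}\nu_{t+1}\cdots\nu_m\qquad(0\leq t\leq m)
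\]
is a monomial. Put $Y_t=y_t-1$ and
$\delta_t=\omega_{j_t}-\wt(x_{j_{t-1}}\nu_t)=\wt(v_t)-\wt(v_{t-1})$. By Lemma~\ref{lem:leading}, the
operator $Y_t$ lowers weights by at least $\delta_t$, and
\begin{equation}\label{eq:stairs}
  \wt(Y_tv_t-v_{t-1})<\wt(v_{t-1}),\qquad
  \wt(Y_{t'}v_t)<\wt(v_t)-\delta_{t'}\quad\text{for }t'\neq t .
\end{equation}
The second inequality holds because $v_t$ does not involve $x_{j_{t'}}$.

The first inequality shows that $Y_{t+1}\cdots Y_mv_m$ is $v_t$ plus terms of lower weight. In
particular,
\begin{equation}\label{eq:good}
  \wt(Y_1Y_2\cdots Y_mv_m-v_0)<\wt(v_0).
\end{equation}
Let $\sigma\in\Sym(m)$ be non-trivial, and let $t$ be the largest index with $\sigma(t)\neq t$. The
second inequality in \eqref{eq:stairs} applies to the factor $Y_{\sigma(t)}$. Since
$\wt(v_m)-\sum_t\delta_t=\wt(v_0)$, we obtain
\begin{equation}\label{eq:bad}
  \wt(Y_{\sigma(1)}\cdots Y_{\sigma(m)}v_m)<\wt(v_0).
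\end{equation}

\smallskip
\emph{Step 2: Linearisation.}
Let $\varphi(Z_1,\dots,Z_k)$ be the homogeneous component of degree $m$ of $r-1$. Choose a monomial
$Z_{i_1}\cdots Z_{i_m}$ which has a coefficient $c\neq0$ in $\varphi$. For
$E\subseteq\{1,\dots,m\}$ let $y^E\in U^k$ be the tuple whose $i$-th entry is the product, in
increasing order, of the $y_t$ with $t\in E$ and $i_t=i$.

Let $s\in G^k$ be arbitrary and put $X_i=s_i-1$. We consider the operator
\[
  \Delta=\sum_{E\subseteq\{1,\dots,m\}}(-1)^{m-|E|}\,r(sy^E).
\]
For the moment we treat the $X_i$ and $Y_t$ as non-commuting variables. Let $R$ be the series
obtained from $r$ by substituting $(1+X_i)\prod_{t\,:\,i_t=i}(1+Y_t)$ for $z_i$. Then $r(sy^E)$
arises from $R$ by setting $Y_t=0$ for $t\notin E$. By inclusion and exclusion, $\Delta$ consists of
those terms of $R$ in which every $Y_t$ occurs.

The series $R-1$ has no terms of degree less than $m$, and its component of degree $m$ is
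\[
  \varphi\Bigl(X_1+\sum_{t\,:\,i_t=1}Y_t,\ \dots,\ X_k+\sum_{t\,:\,i_t=k}Y_t\Bigr).
\]
So the terms of degree $m$ in $\Delta$ are multiples of the products
$Y_{\sigma(1)}\cdots Y_{\sigma(m)}$, and the coefficient of $Y_1\cdots Y_m$ is $c$. Every other term
of $\Delta$ contains all $Y_t$ and at least one more factor. As each $X_i$ and each $Y_t$ strictly
lowers weights, such a term lowers weights by more than $\sum_t\delta_t$. With \eqref{eq:good} and
\eqref{eq:bad} we conclude that
\[
  \wt(\Delta v_m-cv_0)<\wt(v_0).
\]
In particular $\Delta\neq0$. If all $r(sy^E)$ were trivial, then $\Delta$ would vanish, as
$m\geq1$. Hence $sy^E\notin S$ for some $E$.

\smallskip
\emph{Step 3: Measure.}
The tuples $y^E$ lie in $U^k$ and do not depend on $s$. By Step~2 the coset $C$ is covered by the
$2^m$ translates $(C\setminus S)(y^E)^{-1}$. Thus $\mu(C\setminus S)\geq2^{-m}\mu(C)$.
\end{proof}

We return to the tree $\calT$ and average over the orbits.

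\begin{proof}[Proof of Theorem~\ref{thm:identity}]
Let $S\subseteq G^k$ be the closed set on which $r$ vanishes. Suppose that $U$ is an open normal
subgroup of $G$ and that $\mu(S\cap C)>(1-2^{-m})\mu(C)$ for some coset $C$ of $U^k$. We claim that
\begin{equation}\label{eq:claim}
  \Lambda(U)\leq(m-1)\frac{\log p}{p-1}.
\end{equation}
Assertion \eqref{it:identity} is the case $U=G$. In the situation of \eqref{it:probable},
Lemma~\ref{lem:density} provides a suitable subgroup $U=G(n_0)$, and the series $\Lambda(G)$ and
$\Lambda(U)$ differ in only finitely many terms. So it remains to prove the claim.

Let $\xi=(\xi_0,\xi_1,\dots)$ be a ray in $\calT$, with $\xi_n\in L_n$. Since $G$ is a pro-$p$
group, the descending sequence of stabilisers $\St_G(\xi_n)$ can be refined, after omitting
repetitions, to a chain $(H_i)$ as in Section~\ref{sec:notation}. Write
$\St_G(\xi_n)=H_{\kappa(n)}$. Then the orbit $G\xi_n$ is isomorphic to $\Omega_{\kappa(n)}$ and has
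$p^{\kappa(n)}$ elements. By Proposition~\ref{prop:cube} there is no chain of linked levels of
length $m$, so Proposition~\ref{prop:count} applies.

For a $G$-orbit $O\subseteq L_n$ let $U(n-1)^O$ be the permutation group induced by $U(n-1)$ on $O$,
and put
\[
  e_n(\xi)=\frac{\log_p|U(n-1)^{G\xi_n}|}{|G\xi_n|}.
\]
The group $U(n-1)$ is contained in $U\cap K_{\kappa(n-1)}$. Hence $U(n-1)^{G\xi_n}$ embeds in
$(U\cap K_{\kappa(n-1)})/(U\cap K_{\kappa(n)})$, and
\[
  e_n(\xi)\leq\sum_{\kappa(n-1)<i\leq\kappa(n)}\frac{\dim V_i}{p^{\kappa(n)}}
  \leq\sum_{\kappa(n-1)<i\leq\kappa(n)}\frac{\dim V_i}{p^i}.
\]
Therefore $\sum_ne_n(\xi)\leq(m-1)/(p-1)$ for every ray $\xi$.

Finally, $U(n-1)/U(n)$ embeds in the product of the groups $U(n-1)^O$ over all $G$-orbits
$O\subseteq L_n$. With respect to the uniform probability measure on the set of rays this gives
\[
  \frac{\log_p|U(n-1):U(n)|}{|L_n|}
  \leq\sum_{O}\frac{|O|}{|L_n|}\cdot\frac{\log_p|U(n-1)^O|}{|O|}
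  =\int e_n(\xi)\,d\xi .
\]
Summation over $n$ yields \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free} and Corollary~\ref{cor:law}]
If $\hdim(G)>0$, then $\Lambda(G)=\infty$ by Lemma~\ref{lem:series}\eqref{it:zero}, and we use only
this. Assume first that $G$ is a pro-$p$ group. By Lemma~\ref{lem:depth} and
Theorem~\ref{thm:identity}\eqref{it:probable}, each of the countably many non-trivial reduced words
vanishes only on a null set. So almost every $k$-tuple is a basis of an abstract free group. An
infinite sequence of independent Haar random elements is then almost surely a free basis. It is also
almost surely dense, because $G$ is second countable.

For general $G$, Lemma~\ref{lem:series}\eqref{it:sylow} shows that $\Lambda(P_p)=\infty$ for some
Sylow subgroup $P_p$, and $P_p$ contains a non-abelian free subgroup by the first part.

If $G$ satisfies a law of length $\ell$, then every $P_p$ satisfies an identity of depth at most
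$\ell$ by Lemma~\ref{lem:depth}. The corollary follows from
Theorem~\ref{thm:identity}\eqref{it:identity} and Lemma~\ref{lem:series}.
\end{proof}

\begin{example}\label{ex:sharp}
Let $c_1,c_2,\dots$ be non-negative real numbers with $\sum_nc_n\leq1$. In the $p$-regular tree we
choose inductively sets $B_n\subseteq L_{n-1}$ of size $\lfloor c_np^{n-1}\rfloor$, such that no
chosen vertex lies below another one. This is possible, since at most $p^{n-1}\sum_{l<n}c_l$
vertices of $L_{n-1}$ lie below $B_1\cup\dots\cup B_{n-1}$. At each chosen vertex, permute the
subtrees rooted at its descendants cyclically and rigidly. The closed subgroup $G\leq\Gamma(p)$
generated by these automorphisms is elementary abelian, and $|G(n-1):G(n)|=p^{|B_n|}$. So, up to
rounding and finitely many terms, every convergent series with non-negative terms occurs as
$\Lambda(G)$ for an elementary abelian group.
\end{example}

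\section{Spherically transitive groups}

The groups in Example~\ref{ex:sharp} have many orbits, and different levels act on different parts
of the tree. For a spherically transitive group this cannot happen, and we can construct chains
directly.

\begin{proof}[Proof of Theorem~\ref{thm:transitive}]
Let $H_i$ be the stabiliser of the $i$-th vertex of a fixed ray. Then $\Omega_i=L_i$ and
$K_i=G(i)$. Suppose that an element $r\in F_k$ of depth $m$ vanishes on a set $S$ of positive
measure. By Lemma~\ref{lem:density} there are $U=G(n_0)$ and a coset $C$ of $U^k$ with
$\mu(S\cap C)>(1-2^{-m})\mu(C)$.

For $i>n_0$ we have $V_i\cong G(i-1)/G(i)$, so $\dim V_i$ tends to infinity. Choose
$n_0<n_1<\dots<n_m$ such that
\[
  \dim V_i>p^{n_{t-1}}\qquad\text{whenever }i>n_t\text{ and }1\leq t\leq m .
\]
In particular, all levels beyond $n_1$ are active. Pick any $j_m>n_m$, and suppose that $j_t>n_t$
has been found for some $t\geq2$. There are only $p^{n_{t-1}}$ monomials in
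$x_1,\dots,x_{n_{t-1}}$. So some leading monomial of $V_{j_t}$ is divisible by a variable
$x_{j_{t-1}}$ with $j_{t-1}>n_{t-1}$. This level is active, and $j_{t-1}\to j_t$ by
Lemma~\ref{lem:linked}. We obtain a chain of length $m$, contrary to Proposition~\ref{prop:cube}.
The last assertion of the theorem follows from Lemma~\ref{lem:depth}.
\end{proof}

\begin{example}
In Theorem~\ref{thm:transitive} it is not enough that the indices $|G(n-1):G(n)|$ are unbounded.
Let $B\subseteq\bbN$ be infinite with infinite complement. Let $G\leq\Gamma(p)$ consist of all maps
which add a constant to each coordinate $x_i$ with $i\notin B$, and which add to each $x_i$ with
$i\in B$ an arbitrary function of the $x_l$ with $l<i$ and $l\notin B$. This group is closed,
spherically transitive and metabelian. If $i$ is the $t$-th element of $B$, then
$\log_p|G(i-1):G(i)|=p^{i-t}$, which is unbounded.
\end{example}

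\begin{remark}\label{rem:prop}
Let $G\leq\calG$ be a pro-$p$ group of positive dimension. By Theorem~\ref{thm:identity}, each
non-trivial $r\in F_2$ vanishes only on a null set of pairs. As $F_2$ is uncountable, this does not
produce a single pair on which no such $r$ vanishes. It does show that the Cartesian power
$G^{\bbN}$ contains $F_2$: take a dense sequence of pairs in $G^2$ as coordinates, and use the
continuity of $r$. Whether $G$ itself always contains a non-abelian free pro-$p$ subgroup is left
open here.
\end{remark}

\end{document}
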